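\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newtheorem*{cor1}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\SL}{\mathrm{SL}_2(\mathbb R)}

\begin{document}

\title[LDP for the Teichm\"uller flow]{Large deviation principle for the Teichm\"uller flow on affine invariant submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Teichm\"uller geodesic flow on an arbitrary $\SL$-orbit closure in a stratum of translation surfaces. We prove the Large Deviation Principle for empirical means with respect to the affine measure, and compute the rate function. It is the entropy deficit of a measure plus the mass lost at infinity. As consequences, we find the sharp relation between entropy and escape of mass, and show that the affine measure is the only zero of the rate function.
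\end{abstract}

\maketitle

\section{introduction}

Let $(g_t)$ be a continuous flow on a locally compact separable metric space $X$, preserving a Borel probability measure $m$. Large deviation theory asks how unlikely it is that the empirical mean
$$\delta_z^T=\frac1T\int_0^T\delta_{g_tz}\,dt$$
lies near a prescribed measure when $T$ is large. If $X$ is not compact, mass may be lost in the limit. We therefore let $\mathcal M$ be the space of Borel measures $\nu$ on $X$ of total mass $|\nu|\le1$, with the vague topology. Placing the missing mass at $\infty$ identifies $\mathcal M$ with the compact space of probability measures on $\widehat X=X\cup\{\infty\}$.

{\it The Large Deviation Principle} (the LDP) holds with a lower semi-continuous {\it rate function} $\mathscr I\colon\mathcal M\to[0,\infty]$ if the following bounds are satisfied:
\begin{itemize}
\item[-] (lower bound) for all open $\mathcal G\subset\mathcal M$,
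\begin{equation}\label{low}
\liminf_{T\to\infty}\frac1T\log m\{z\colon\delta_z^T\in\mathcal G\}\ge-\inf_{\mathcal G}\mathscr I;
\end{equation}
\item[-] (upper bound) for all closed $\mathcal K\subset\mathcal M$,
\begin{equation}\label{up}
\limsup_{T\to\infty}\frac1T\log m\{z\colon\delta_z^T\in\mathcal K\}\le-\inf_{\mathcal K}\mathscr I.
\end{equation}
\end{itemize}
See \cite{DZ} for the general theory. For uniformly hyperbolic systems on compact spaces the LDP is classical \cite{Kif,You}. Beyond them it is known, for example, for topologically exact interval maps with non-flat critical points \cite{CRT}, and for a class of unimodal maps with a flat one \cite{CT}.

This paper concerns the Teichm\"uller flow $g_t=\operatorname{diag}(e^t,e^{-t})$ on a stratum of translation surfaces of area one. The flow is not uniformly hyperbolic and the stratum is not compact. For the Masur--Veech measure, the central limit theorem is due to Bufetov \cite{Buf} and exponential mixing to Avila, Gou\"ezel and Yoccoz \cite{AGY}. Avila and Gou\"ezel \cite{AG} extended the latter to all affine measures.

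Several large deviation estimates are also available. Athreya \cite{Ath} bounded the probability of spending a long time outside a compact set. Ara\'ujo and Bufetov \cite{AB} obtained exponential bounds for deviations of time averages with respect to the Masur--Veech measure. Al-Saqban et al.\ \cite{AAE} bounded the size of the set of deviating directions on an individual surface. All of these are upper estimates. To our knowledge, the LDP has remained open for every stratum of genus at least two. For recent work on large deviations in the parallel setting of homogeneous spaces, see Kim and Mor \cite{KM}.

Our aim is to prove the LDP for all strata, and for all orbit closures in them. From now on, $m$ is an ergodic $\SL$-invariant probability measure on a stratum of translation surfaces of area one, and $X$ is its support. By Eskin and Mirzakhani \cite{EM}, the cone over $X$ is locally a complex linear subspace in period coordinates. We denote its complex dimension by $d$. The sets $X$ are the {\it affine invariant submanifolds}, and they are exactly the $\SL$-orbit closures \cite{EMM}. If $X$ is a component of a stratum of genus $g$ with $k$ singular points, then $m$ is the Masur--Veech measure and $d=2g+k-1$.

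Let $\mathcal M(g)$ be the set of flow-invariant elements of $\mathcal M$. For $\nu\in\mathcal M(g)$, let $h(\nu)$ be $|\nu|$ times the entropy of $g_1$ with respect to $\nu/|\nu|$, with $h(0)=0$. Define
$$\mathscr I(\nu)=\begin{cases}d|\nu|-h(\nu)+(1-|\nu|)&\text{if }\nu\in\mathcal M(g);\\ \infty&\text{otherwise.}\end{cases}$$

\begin{theorema}
The Teichm\"uller flow on every affine invariant submanifold satisfies the Large Deviation Principle with respect to $m$, with rate function $\mathscr I$.
\end{theorema}

The term $d|\nu|-h(\nu)$ is familiar from Anosov flows. The last term says that each unit of time spent at infinity costs a factor $e^{-1}$, whatever the submanifold is. In particular, mass escapes at a finite exponential cost, which is why we use the vague topology.

The proof adapts the main idea of Chung and Takahasi \cite[Sect.~2.2]{CT}. In their setting a flat critical point keeps orbits away from an inducing domain for a long time. They control these orbits by a {\it specification-like property} of the first return time $R$: the tail $\{R>n\}$ contains a returning piece, with $R\le(1+\varepsilon)n$, which is smaller by only a polynomial factor. Returning pieces can then be assembled into horseshoes.

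We induce on a large compact set, and the cusp takes the place of the flat critical point. Two features are different. The tail is exponentially small, so its exact exponent enters the rate function. Also, long excursions carry entropy, so they have to be counted. Proposition \ref{spec} deals with both points. We combine it with the geometry of the norm introduced in \cite{AGY}, and with the usual construction of orbits from separated sets \cite{EKW,You}.

For a continuous function $\phi\colon X\to\mathbb R$ vanishing at infinity, put
$$q_\phi(s)=\inf\left\{\mathscr I(\nu)\colon\nu\in\mathcal M,\ \int\phi\,d\nu=s\right\}.$$

\begin{cor1}\
\begin{itemize}
\item[(i)] The function $q_\phi$ is convex and vanishes only at $\int\phi\,dm$. For every non-degenerate interval $J$ meeting the interior of $\{q_\phi<\infty\}$,
$$\lim_{T\to\infty}\frac1T\log m\left\{z\colon\frac1T\int_0^T\phi(g_tz)\,dt\in J\right\}=-\inf_Jq_\phi.$$
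\item[(ii)] Let $\theta\in(0,1)$ and $\varepsilon>0$. There is a compact set $K_0$ such that for every compact $K\supset K_0$ and all large $T$,
$$e^{-(\theta+\varepsilon)T}\le m\{z\colon\delta_z^T(X\setminus K)\ge\theta\}\le e^{-(\theta-\varepsilon)T}.$$
\end{itemize}
\end{cor1}

Part (ii) identifies the exponent in estimates of Athreya's type. The next theorem shows that the entropy at infinity equals $d-1$.

\begin{theoremb}
If invariant probability measures $\nu_n$ converge to $\nu$ in $\mathcal M$, then
$$\limsup_{n\to\infty}h(\nu_n)\le h(\nu)+(d-1)(1-|\nu|).$$
Every $\nu\in\mathcal M(g)$ is the limit of compactly supported invariant probability measures whose entropies converge to the right-hand side.
\end{theoremb}

Inequalities of this kind are known for the modular surface \cite{ELMV}, rank one homogeneous spaces \cite{EKP} and countable Markov shifts \cite{ITV}. As in those works, we code long excursions separately from the rest of an orbit. For strata, the number $d-1$ also appears as the growth rate of closed geodesics in the thin part, by Eskin, Mirzakhani and Rafi \cite{EMR} and Hamenst\"adt \cite{Ham}. We do not use these counting results.

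Our last theorem describes the zeros of the rate function.

\begin{theoremc}
We have $\mathscr I(\nu)=0$ if and only if $\nu=m$. Equivalently, $h(m)=d$ and every other invariant probability measure on $X$ has smaller entropy.
\end{theoremc}

For strata, the second statement is a theorem of Bufetov and Gurevich \cite{BG}. The situation contrasts with \cite{CT}, where long excursions have subexponential cost and create additional zeros. Here $\mathscr I((1-\theta)m)=\theta$.

The paper has four more sections. In Sect.~2 we estimate Bowen balls, glue orbits, and prove the specification-like property. Sect.~3 contains the upper bound. In Sect.~4 we prove the lower bound and finish the proof of Theorem A. The remaining statements are proved in Sect.~5.

\section{Preliminaries}

We first describe the geometry of $X$, and then study first returns to a compact set.

\subsection{Period coordinates}\label{coord}
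By \cite[Definition 1.1 and Theorem 1.4]{EM}, $X$ is a properly immersed suborbifold of the stratum. Add a level structure and separate the local branches. This gives a connected manifold $X'$ with an $\SL$-action, an ergodic invariant probability measure of full support, and a proper finite-to-one equivariant map onto $X$ which sends this measure to $m$.

Push-forward by this map is vaguely continuous. It maps invariant measures onto invariant measures, and preserves their mass and entropy. By the Contraction Principle \cite{DZ}, it is enough to prove Theorems A and B for $X'$. Until the end of Sect.~\ref{escape} we write $X$ for $X'$. The flow is mixing for $m$ by the Howe--Moore theorem.

Let $\widetilde Y$ be the universal cover of the cone over $X$, and $\widetilde X\subset\widetilde Y$ the locus of area one. Periods define a local diffeomorphism
$$\widetilde Y\to V\oplus iV,\qquad z\mapsto x_z+iy_z,$$
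where $V$ is a $d$-dimensional subspace of the real relative cohomology of the surface. The area of $z$ is $\langle x_z,y_z\rangle$, for a bilinear form on $V$. The flow acts on periods and on tangent vectors by $g_t(a+ib)=e^ta+ie^{-t}b$.

The $m$-measure of a small subset of $\widetilde X$ is the Lebesgue measure of its dilates by factors in $(0,1)$. Deck transformations preserve this measure, so they act on $V$ with determinant $\pm1$.

For $v\in V\oplus iV$ put
$$\|v\|_z=\sup_\gamma\frac{|v(\gamma)|}{|(x_z+iy_z)(\gamma)|},$$
where $\gamma$ ranges over the saddle connections of $z$. We use the following properties.

\begin{itemize}
\item[(N1)] This is a continuous, deck-invariant Finsler metric, and the associated distance on $\widetilde Y$ is complete. Along a path of length $\ell$, the norm of a fixed vector changes by a factor of at most $e^\ell$. See \cite[Sect.~2.2.2]{AGY} and \cite[Sect.~5]{AG}.
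\item[(N2)] For $a,b\in V$, we have $\|a\|_z,\|b\|_z\le\|a+ib\|_z$. In particular $\|x_z\|_z,\|y_z\|_z\le1$. The function $t\mapsto\|g_ta\|_{g_tz}$ is non-decreasing, and $t\mapsto\|g_t(ib)\|_{g_tz}$ is non-increasing. The flow and the dilations $z\mapsto e^tz$ have unit speed. All of this follows directly from the definition.
\item[(N3)] Put $E^u(z)=\{a\in V\colon\langle a,y_z\rangle=0\}$. For $m$-a.e.\ $z$, the supremum of $\|a\|_z/\|g_ta\|_{g_tz}$ over $a\in E^u(z)\setminus\{0\}$ tends to $0$ as $t\to\infty$. See \cite{For} and \cite[Sect.~4]{AG}.
\end{itemize}

\begin{lemma}\label{chart}
Let $z\in\widetilde X$.
\begin{itemize}
\item[(i)] If $\|v\|_z\le1/2$, the segment of periods $x_z+iy_z+sv$, $0\le s\le1$, lifts to a path from $z$ of length at most $2\|v\|_z$. We denote its endpoint by $z+v$.
\item[(ii)] If $w\in\widetilde Y$ and $\dist(z,w)\le1/4$, then $w=z+v$ with $\|v\|_z\le2\dist(z,w)$.
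\item[(iii)] For $a,b\in V$, we have $|\langle a,b\rangle|\le16\|a\|_z\|b\|_z$. In (i), the area of $z+v$ differs from $1$ by at most $40\|v\|_z$.
\end{itemize}
\end{lemma}

\begin{proof}
As long as the lift exists, its length $\ell(s)$ satisfies $\ell'\le e^\ell\|v\|_z$ by (N1). Hence $\ell(s)\le-\log(1-s\|v\|_z)$, and completeness gives (i).

Along a path of length $\ell$ from $z$, periods change by a vector of norm at most $e^\ell-1$ at $z$. So a short path lies in the chart $v\mapsto z+v$, by uniqueness of lifts. This gives (ii).

If $\|a\|_z=\|b\|_z=1/4$, the areas of $z\pm(a+ib)$ are positive and add up to $2+2\langle a,b\rangle$. Replacing $b$ by $-b$ as well, we get $|\langle a,b\rangle|<1$. This proves the first claim in (iii). The second follows by expanding the area.
\end{proof}

Two segments with the same endpoints satisfying the hypothesis of (i) correspond under the flow, so $g_t(z+v)=g_tz+g_tv$ whenever both sides are defined.

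\subsection{Bowen balls}
For $z,w\in X$ and $t\ge0$, define
$$\dist_t(z,w)=\min_{\tilde z,\tilde w}\ \max_{0\le s\le t}\dist(g_s\tilde z,g_s\tilde w),$$
where the minimum is over lifts to $\widetilde X$. Let $B_t(z,\rho)$ be the closed ball for this metric. It is essential to measure distances in the cover, since different excursions into the cusp may stay close to each other in $X$. Neighborhoods of subsets of $X$ are taken with respect to $\dist_0$. Closed bounded sets are compact, by (N1).

For a compact set $K\subset X$, fix $\rho_K\in(0,1/100)$ such that distinct lifts of any point in the $1$-neighborhood of $K$ are more than $10\rho_K$ apart. If $g_tz\in K$ and $\rho\le\rho_K$, then
\begin{equation}\label{concat}
\dist_t(z,w)\le\rho,\quad\dist_s(g_tz,g_tw)\le\rho\quad\Longrightarrow\quad\dist_{t+s}(z,w)\le\rho.
\end{equation}
Indeed, only one lift of $g_tw$ is within $\rho$ of a given lift of $g_tz$.

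\begin{lemma}\label{volume}
For every compact $K$ and $\rho\in(0,\rho_K]$ there is $C>1$ such that, whenever $z\in K$ and $g_tz\in K$,
$$C^{-1}e^{-dt}\le m(B_t(z,\rho))\le Ce^{-dt}.$$
\end{lemma}

\begin{proof}
Lift $z$ to $\widetilde X$ and put
$$Q(r)=\{a+ib\colon\|g_ta\|_{g_tz}\le r,\ \|b\|_z\le r\}.$$
The Lebesgue measure of $Q(r)$ is $r^{2d}e^{-dt}\omega(z)\omega(g_tz)$, where $\omega(z)$ is the volume of the unit ball of $\|\cdot\|_z$ in $V$. The function $\omega$ is positive, continuous and deck-invariant. So it is bounded above and below over $K$.

The set of $w\in\widetilde X$ with $\dist(g_sz,g_sw)\le\rho$ for $0\le s\le t$ projects bijectively onto $B_t(z,\rho)$. Let $B'$ be the union of its dilates by $e^\sigma$, $|\sigma|\le\rho$. The Lebesgue measure of $B'$ is $(e^{2d\rho}-e^{-2d\rho})m(B_t(z,\rho))$. It therefore suffices to show that
$$z+Q(\rho/100)\subset B'\subset z+Q(4\rho).$$

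The second inclusion is Lemma \ref{chart}(ii) at times $0$ and $t$. For the first, let $v\in Q(r)$ with $r=\rho/100$. By (N2), $\|g_sv\|_{g_sz}\le2r$ for $0\le s\le t$. So the orbit of $z+v$ stays within $4r$ of that of $z$. By Lemma \ref{chart}(iii), a dilation by $e^\sigma$ with $|\sigma|\le80r$ brings it into $\widetilde X$.
\end{proof}

\subsection{Gluing orbit segments}

\begin{lemma}\label{glue}
For every compact $K$ and $\rho>0$ there is $\tau>0$ with the following property. Let $z_1,\ldots,z_k\in K$ and $t_1,\ldots,t_k\ge0$ satisfy $g_{t_j}z_j\in K$. Put $s_1=0$ and $s_{j+1}=s_j+t_j+\tau$. Then there is $w\in X$ with $\dist_{t_j}(g_{s_j}w,z_j)\le\rho$ for all $j$.
\end{lemma}

\begin{proof}
Call a path in $\widetilde X$ {\it unstable} if the imaginary part of the periods is constant along it. Such a path is tangent to $E^u$. By (N2), its length does not increase in backward time.
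\medskip

\noindent{\it Step 1: \underline{Local product.}}
We claim that there is $C_0$ such that, for small $\eta$ and $p,q\in\widetilde X$ with $\dist(p,q)\le\eta$, there is a point $[p,q]\in\widetilde X$ with two properties. It is joined to $p$ by an unstable path of length at most $C_0\eta$, and
$$\dist(g_s[p,q],g_sq)\le C_0\eta\quad\text{for all }s\ge0.$$

By Lemma \ref{chart}, $\lambda=\langle x_q,y_p\rangle^{-1}=1+O(\eta)$. Set $[p,q]=p+(\lambda x_q-x_p)$. The vector $\lambda x_q-x_p$ belongs to $E^u(p)$ and has norm $O(\eta)$. Moreover $[p,q]=q+v$ with $v=(\lambda-1)x_q+i(y_p-y_q)$. By (N2),
$$\|g_sv\|_{g_sq}\le|\lambda-1|+\|y_p-y_q\|_q=O(\eta)\qquad(s\ge0).$$
The claim follows.
\medskip

\noindent{\it Step 2: \underline{Construction.}}
By (N3) and continuity there are $z_*\in X$, $t_*>0$ and a neighborhood $O$ of $z_*$ such that $g_{t_*}$ at least doubles the vectors of $E^u(z)$ for all $z\in O$. Enlarge $K$ to contain $z_*$ and $g_{t_*}z_*$. Decrease $\rho$ so that $\rho<1$ and $B_0(z_*,\rho)\subset O$. It suffices to treat sequences in which every second pair $(z_j,t_j)$ is $(z_*,t_*)$. The general case then follows with gap $2\tau+t_*$.

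Put $C_1=C_0(C_0+2)$, and take $\eta$ small with $5C_1\eta<\rho$. By mixing and compactness there is $\tau$ such that, for any $p,z$ in the $1$-neighborhood of $K$, some $q\in B_0(p,\eta)$ satisfies $g_\tau q\in B_0(z,\eta)$.

We construct points $w_j\in\widetilde X$ and lifts $\tilde z_j$ such that
\begin{equation}\label{follow}
\dist(g_{s_j+s}w_j,g_s\tilde z_j)\le C_1\eta\quad\text{for all }s\ge0.
\end{equation}
Start with $w_1=\tilde z_1$. Given $w_j$, put $p=g_{s_j+t_j}w_j$. Choose $q$ within $\eta$ of $p$ such that $g_\tau q$ is within $\eta$ of a lift $\tilde z_{j+1}$. Define $w_{j+1}$ by
$$g_{s_{j+1}}w_{j+1}=[\,g_\tau[p,q],\ \tilde z_{j+1}\,].$$
Step 1 gives \eqref{follow} for $j+1$. It also gives an unstable path $c_j$ from $w_j$ to $w_{j+1}$ whose image under $g_{s_j+t_j}$ has length at most $C_1\eta$.
\medskip

\noindent{\it Step 3: \underline{Summation of the corrections.}}
We claim that
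\begin{equation}\label{correct}
\operatorname{length}(g_{s_l+t_l}c_j)\le2^{-\lfloor(j-l)/2\rfloor}C_1\eta\qquad(l\le j).
\end{equation}
We use induction on $j$ and, for fixed $j$, descending induction on $l$. The bounds already obtained, together with \eqref{follow}, place $g_{s_l}c_j$ within $5C_1\eta<\rho$ of $\tilde z_l$. So when $(z_l,t_l)=(z_*,t_*)$, flowing back from time $s_l+t_l$ to time $s_l$ halves the length. At other times the length does not increase. This proves \eqref{correct}.

By \eqref{follow} and \eqref{correct}, the orbit of $w_k$ follows each segment within $5C_1\eta$. Let $w$ be its projection to $X$.
\end{proof}

\subsection{Specification-like property of the first return time}
Let $\sys(z)$ be the length of the shortest saddle connection of $z$. It is bounded above on $X$, and the sets $\{\sys\ge\kappa\}$, $\kappa>0$, form an exhaustion by compact sets. Let $u_r=\left(\begin{smallmatrix}1&r\\0&1\end{smallmatrix}\right)$.

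We use the recurrence estimate of Eskin and Masur \cite{EMa} and Athreya \cite{Ath}, in the form given in \cite[Sect.~6]{AG}. For $\beta\in(0,1/4)$, put $W=\max\{1,\sys^{-1-\beta}\}$. There is $C_\beta$ such that for all $z$ and $t\ge0$,
\begin{equation}\label{margulis}
\int_0^1W(g_tu_rz)\,dr\le C_\beta e^{-(1-2\beta)t}W(z)+C_\beta.
\end{equation}

\begin{lemma}\label{tail}\
\begin{itemize}
\item[(i)] For every $\varepsilon\in(0,1/2)$ there is a compact set $K_\varepsilon$ such that, for every compact $K'$, there is $C$ with
$$m\{z\in K'\colon g_sz\notin K_\varepsilon\text{ for }0\le s\le T\}\le Ce^{-(1-\varepsilon)T}\qquad(T\ge0).$$
\item[(ii)] For every compact $K$ there is $c>0$ with
$$m\{z\colon g_sz\notin K\text{ for }0\le s\le T\}\ge ce^{-T}\qquad(T\ge0).$$
\end{itemize}
\end{lemma}

\begin{proof}
(i) Put $\beta=\varepsilon/3$. Choose $t$ such that $e^{2t}$ is an integer and $4C_\beta\le e^{\beta t}$. Let $K_\varepsilon=\{W\le2e^t\}$. Note that $W(u_rz)\le2W(z)$ for $|r|\le1$.

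Fix $z$, and divide $[0,1)$ into intervals of {\it level} $k$, of length $e^{-2kt}$. Call such an interval {\it high} if it contains $r$ with $g_{jt}u_rz\notin K_\varepsilon$ for $0\le j\le k$. Let $S_k$ be the integral of $W(g_{kt}u_rz)$ over the high intervals of level $k$.

Let $J$ be one of them, with left endpoint $r_J$, and put $z_J=g_{kt}u_{r_J}z$. Then $W(z_J)>e^t$. By \eqref{margulis},
\begin{align*}
\int_JW(g_{(k+1)t}u_rz)\,dr&=|J|\int_0^1W(g_tu_rz_J)\,dr\\
&\le2C_\beta e^{-(1-2\beta)t}|J|W(z_J)\le e^{-(1-\varepsilon)t}\int_JW(g_{kt}u_rz)\,dr.
\end{align*}
Every high interval of level $k+1$ lies in one of level $k$. Hence $S_k\le2W(z)e^{-(1-\varepsilon)kt}$. Since $W\ge1$, this also bounds the total length of the high intervals. To obtain (i), use the $u_r$-invariance of $m$ and integrate over $z$ in the compact set $\bigcup_{0\le r\le1}u_{-r}K'$.

(ii) Let $D=\sup\sys$. If a shortest saddle connection of $z$ makes an angle at most $e^{-2s}$ with the vertical, then $\sys(g_sz)\le2De^{-s}$. Since $m$ is invariant under rotations and under $g_s$, we get $m\{\sys<\kappa\}\ge c'\kappa^2$ for small $\kappa$.

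Take $\kappa$ small with $K\subset\{\sys\ge\kappa\}$. A surface with $\sys<\kappa e^{-T/2}$ stays outside $K$ during $[-T/2,T/2]$. Invariance under $g_{T/2}$ gives (ii).
\end{proof}

Write $f=g_1$. For a compact set $K$ of positive measure, let
$$R(z)=\inf\{n\ge1\colon f^nz\in K\}\qquad(z\in K)$$
be the first return time. The next proposition is our version of the specification-like property of \cite{CT}.

\begin{prop}\label{spec}
Let $\varepsilon\in(0,1/2)$. Let $K$ be a compact set of positive measure containing the $2$-neighborhood of $K_\varepsilon$, and let $0<\rho\le\rho_K$.
\begin{itemize}
\item[(i)] There is $C$ such that, for every $\ell$, the set $\{R=\ell\}$ can be split into at most $Ce^{(d-1+\varepsilon)\ell}$ sets of $\dist_\ell$-diameter at most $\rho$.
\item[(ii)] For every large $n$ there is $\ell$ with $n<\ell\le(1+2\varepsilon)n$ such that $\{R=\ell\}$ contains at least $e^{(d-1-\varepsilon)\ell}$ points at mutual $\dist_\ell$-distance greater than $\rho$.
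\end{itemize}
\end{prop}

\begin{proof}
Let $R(z)=\ell\ge2$ and $w\in B_\ell(z,\rho)$. The flow has unit speed, so $g_sw\notin K_\varepsilon$ for $1\le s\le\ell-1$, and $fw$ lies in the $2$-neighborhood of $K$. By Lemma \ref{tail}(i),
\begin{equation}\label{return}
m\bigg(\bigcup_{R(z)=\ell}B_\ell(z,\rho)\bigg)\le Ce^{-(1-\varepsilon)\ell}.
\end{equation}
Take a maximal subset of $\{R=\ell\}$ with mutual distances greater than $\rho/2$. The balls of radius $\rho/4$ around its points are disjoint. So Lemma \ref{volume} and \eqref{return} bound its cardinality by a constant times $e^{(d-1+\varepsilon)\ell}$. The balls of radius $\rho/2$ cover $\{R=\ell\}$, which proves (i).

For (ii), decompose orbits into complete excursions from $K$. By ergodicity and Lemma \ref{tail}(ii),
$$\sum_{\ell>n}(\ell-n)\,m\{R=\ell\}=m\{z\colon f^kz\notin K\text{ for }0\le k<n\}\ge ce^{-n}.$$
Since $(1-\varepsilon)(1+2\varepsilon)>1$, \eqref{return} shows that the terms with $\ell>(1+2\varepsilon)n$ contribute $o(e^{-n})$. Hence some $\ell\in(n,(1+2\varepsilon)n]$ satisfies $m\{R=\ell\}\ge c'n^{-2}e^{-n}$.

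Take a maximal subset of $\{R=\ell\}$ with mutual distances greater than $\rho$. The balls of radius $\rho$ around its points cover $\{R=\ell\}$. By Lemma \ref{volume}, it has at least $c''n^{-2}e^{d\ell-n}$ points. This exceeds $e^{(d-1-\varepsilon)\ell}$ for large $n$.
\end{proof}

\section{Proof of the upper bound}

We first treat the time-one map, and then pass to the flow. For an $f$-invariant $\nu\in\mathcal M$, define $h(\nu)$ as before and put
$$h^*(\nu)=h(\nu)+(d-1)(1-|\nu|).$$
Thus $\mathscr I=d-h^*$ on $\mathcal M(g)$. Regarded as a probability measure on $\widehat X$, with $\infty$ as a fixed point, $\nu$ has entropy $h(\nu)$.

\subsection{Estimate for the time-one map}
Write $\bar\delta_z^n=\frac1n\sum_{k=0}^{n-1}\delta_{f^kz}$.

\begin{prop}\label{discrete}
Let $\nu\in\mathcal M$ be $f$-invariant and let $A>h^*(\nu)$. There is a neighborhood $\mathcal U$ of $\nu$ such that
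$$\limsup_{n\to\infty}\frac1n\log m\{z\colon\bar\delta_z^n\in\mathcal U\}\le A-d.$$
\end{prop}

\begin{proof}
Let $\varepsilon>0$ be so small that $\kappa=(d-1+2\varepsilon)(1+\varepsilon)<d$.
\medskip

\noindent{\it Step 1: \underline{Choice of a partition.}}
Choose $K$ as in Proposition \ref{spec}, with $\nu(\partial K)=0$ and $\nu(X\setminus K)<\varepsilon$. Put $\rho=\rho_K$. Choose an integer $L\ge1/\varepsilon$ such that, for $\ell>L$, Proposition \ref{spec}(i) splits $\{R=\ell\}$ into at most $e^{(d-1+2\varepsilon)\ell}$ sets. Fix such a splitting for every $\ell$, and call the set containing a point its {\it label}.

Let $\mathcal P$ be a finite partition of $\widehat X$ with $\nu$-null boundaries, such that one element is $\widehat X\setminus K$ and all others have $\dist_L$-diameter at most $\rho$. The {\it name} of $z$ is the list of the elements of $\mathcal P$ containing $z,fz,\ldots,f^{n-1}z$.
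\medskip

\noindent{\it Step 2: \underline{Counting names.}}
The entropy of $\nu$ relative to $\mathcal P$ is at most $h(\nu)$. So there are $k$ and a strictly positive probability vector $P$ on words of length $k$ such that
$$-\sum_\xi\nu(\xi)\log P(\xi)<k(h(\nu)+\varepsilon),$$
where $\nu(\xi)$ is the measure of the corresponding cylinder in $\widehat X$. Cylinders have null boundaries. Hence there is a neighborhood $\mathcal U$ of $\nu$ on which this inequality persists, and on which $\widehat X\setminus K$ has measure less than $1-|\nu|+2\varepsilon$.

Let $\bar\delta_z^n\in\mathcal U$ with $n$ large. Cut the name of $z$ into consecutive blocks of length $k$. For at least one of the $k$ possible offsets, the product of $P$ over the complete blocks is at least $e^{-(h(\nu)+2\varepsilon)n}$. For a fixed offset, these products sum to $1$ over all sequences of blocks. Therefore such points $z$ have at most
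$$k(\#\mathcal P)^{2k}e^{(h(\nu)+2\varepsilon)n}$$
different names.
\medskip

\noindent{\it Step 3: \underline{Completing the excursions.}}
For $m$-a.e.\ $z$ there are minimal integers $a\ge1$ and $b\ge0$ with $f^{-a}z\in K$ and $f^{n+b}z\in K$. The orbit from time $-a$ to time $n+b$ is a concatenation of complete excursions. Their starting times and lengths are determined by $a$, $b$ and the name of $z$.

Record the label of the first excursion, and that of each excursion longer than $L$. An excursion of length $\ell$ contains $\ell-1$ iterates outside $K$. So if $\bar\delta_z^n\in\mathcal U$, the excursions longer than $L$ have total length at most
$$(1+\varepsilon)\big((1-|\nu|+2\varepsilon)n+a+b\big).$$
Given $a$, $b$ and the name, the number of possible lists of labels is thus at most a constant times
$$\exp\big(\kappa((1-|\nu|+2\varepsilon)n+a+b)\big).$$

Two points with the same $a$, $b$, name and labels are $\rho$-close along each excursion. For labeled excursions this is the defining property of a label, and for the others it follows from the choice of $\mathcal P$. By \eqref{concat}, their images under $f^{-a}$ lie in one ball $B_{n+a+b}(\cdot,\rho)$ whose center starts and ends in $K$. By Lemma \ref{volume}, this ball has measure at most $Ce^{-d(n+a+b)}$. Summing over all data, we obtain
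$$m\{z\colon\bar\delta_z^n\in\mathcal U\}\le C'e^{(h(\nu)+2\varepsilon+\kappa(1-|\nu|+2\varepsilon)-d)n}\sum_{a,b\ge0}e^{-(d-\kappa)(a+b)}.$$
The series converges. The coefficient of $n$ in the exponent tends to $h^*(\nu)-d$ as $\varepsilon\to0$, and the proposition follows.
\end{proof}

\subsection{Estimate for the flow}

\begin{prop}\label{upper}
For every $\nu\in\mathcal M$ and every real $A<\mathscr I(\nu)$ there is a neighborhood $\mathcal U$ of $\nu$ such that
$$\limsup_{T\to\infty}\frac1T\log m\{z\colon\delta_z^T\in\mathcal U\}\le-A.$$
\end{prop}

\begin{proof}
The measures $\delta_z^T$ and $\delta_z^{\lfloor T\rfloor}$ differ by $O(1/T)$ in total variation, so it is enough to consider integer times. The map $\Psi(\mu)=\int_0^1(g_s)_*\mu\,ds$ is continuous on $\mathcal M$ and sends $\bar\delta_z^n$ to $\delta_z^n$.

Let $\mu\in\Psi^{-1}(\nu)$. If $\mu$ is not $f$-invariant, some neighborhood of $\mu$ contains no $\bar\delta_z^n$ with $n$ large. If $\mu$ is $f$-invariant, then $\nu\in\mathcal M(g)$ and $|\mu|=|\nu|$. Moreover $h(\mu)=h(\nu)$, because all the measures $(g_s)_*\mu$ have the same entropy and entropy commutes with integration. In this case Proposition \ref{discrete} applies.

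In both cases $\mu$ has an open neighborhood whose probability decays with exponent at least $A$. Finitely many of these cover the compact set $\Psi^{-1}(\nu)$. Their union contains $\Psi^{-1}(\mathcal U)$ for some neighborhood $\mathcal U$ of $\nu$.
\end{proof}

\section{Proof of the lower bound}

We glue typical segments of ergodic measures to the long excursions given by Proposition \ref{spec}(ii).

\subsection{Construction of separated orbits}

\begin{prop}\label{horse}
Let $\nu\in\mathcal M(g)$, let $\mathcal U$ be a neighborhood of $\nu$, and let $A<h^*(\nu)$. There are a compact set $K^*$ and $\rho\in(0,\rho_{K^*}]$ such that, for every large integer $n$, there is a set $F_n\subset X$ with the following properties:
\begin{itemize}
\item[(i)] $\#F_n\ge e^{An}$, and $\dist_n(w,w')>2\rho$ for distinct $w,w'\in F_n$;
\item[(ii)] $g_sF_n\subset K^*$ for $0\le s\le n$;
\item[(iii)] $\delta_z^n\in\mathcal U$ for all $w\in F_n$ and $z\in B_n(w,\rho)$.
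\end{itemize}
\end{prop}

\begin{proof}
We may assume that $\mathcal U$ consists of the measures $\mu$ with $|\int\phi\,d\mu-\int\phi\,d\nu|<6\eta$ for all $\phi$ in a finite set $\Phi$ of compactly supported continuous functions.

Consider the ergodic decomposition of $\nu$ on $\widehat X$. The function $h^*$ commutes with it, and $h^*(\delta_\infty)=d-1$. Group together components on which the integrals of the functions in $\Phi$ are close, and choose one of large $h^*$ in each group. This gives ergodic probability measures $\nu_1,\ldots,\nu_r$ on $\widehat X$, positive weights $p_j$ of sum $1$, and real numbers $h_j<h^*(\nu_j)$, such that
$$\sum_jp_jh_j>A,\qquad\bigg|\sum_jp_j\int\phi\,d\nu_j-\int\phi\,d\nu\bigg|<\eta\quad(\phi\in\Phi).$$
One of the $\nu_j$ may be $\delta_\infty$. In that case take $\varepsilon\in(0,1/2)$ with $h_j<d-1-\varepsilon$, and otherwise take $\varepsilon=1/4$.

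Choose $K$ as in Proposition \ref{spec}, containing the $1$-neighborhood of the supports of the functions in $\Phi$, and with $\nu_j(K)>4/5$ whenever $\nu_j\ne\delta_\infty$. We claim that for all small $\rho>0$ and each $j$, there are arbitrarily large $\ell_j$ and sets $E_j\subset K\cap g_{-\ell_j}K$ such that:
\begin{itemize}
\item[-] $\#E_j\ge e^{h_j\ell_j}$, and distinct points of $E_j$ have $\dist_{\ell_j}$-distance greater than $4\rho$;
\item[-] $|\int\phi\,d\delta_z^{\ell_j}-\int\phi\,d\nu_j|<\eta$ for all $z\in E_j$ and $\phi\in\Phi$.
\end{itemize}
\medskip

\noindent{\it Case I: \underline{$\nu_j=\delta_\infty$}.}
Use Proposition \ref{spec}(ii) with $4\rho$ in place of $\rho$. An excursion of length $\ell$ avoids the supports of the functions in $\Phi$ between times $1$ and $\ell-1$. So the averages along it are $O(1/\ell)$.
\medskip

\noindent{\it Case II: \underline{$\nu_j(X)=1$}.}
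Choose $s>0$ such that $g_s$ is ergodic for $\nu_j$. This holds for all but countably many $s$. Apply Katok's entropy formula \cite[Theorem 1.1]{Kat} to $g_s$ on $\widehat X$. The inclusion of $(X,\dist_0)$ in $\widehat X$ is uniformly continuous. Hence, for small $\rho$ and all large multiples $\ell$ of $s$, every set of $\nu_j$-measure at least $1/2$ contains $e^{h_j\ell}$ points at mutual $\dist_\ell$-distance greater than $4\rho$.

By the ergodic theorem, the points of $K\cap g_{-\ell}K$ with the required averages form such a set when $\ell$ is large. This proves the claim.
\medskip

Fix $\rho$ as in the claim, so small that each $\phi\in\Phi$ varies by less than $\eta$ on balls of radius $2\rho$. Let $\tau$ be given by Lemma \ref{glue}. Only now choose the $\ell_j$, much larger than $\tau$.

For large $n$ put $k_j=\lfloor p_jn/(\ell_j+\tau)\rfloor$. Choose $k_1$ points of $E_1$, then $k_2$ points of $E_2$, and so on, allowing repetitions. Glue the corresponding segments by Lemma \ref{glue}. Let $F_n$ contain one resulting point for each choice. The total length, including gaps, lies between $n-O(1)$ and $n$.

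Two different choices differ in some segment, which is followed during the same time interval in both. So the resulting points have $\dist_n$-distance greater than $2\rho$. Moreover
$$\liminf_{n\to\infty}\frac1n\log\#F_n\ge\sum_jp_jh_j\frac{\ell_j}{\ell_j+\tau}>A$$
if the $\ell_j$ are large enough. This proves (i).

The orbits stay within a bounded distance of $K$ up to time $n$, which gives (ii). For (iii), there are three errors of size at most $\eta$: from the choice of the $\nu_j$, from the averages on $E_j$, and from shadowing. The gaps and the rounding contribute less than $\eta$ each when the $\ell_j/\tau$ and $n$ are large. Finally, decreasing $\rho$ to at most $\rho_{K^*}$ preserves (i)--(iii).
\end{proof}

\subsection{End of the proof of Theorem A}
The balls $B_n(w,\rho)$, $w\in F_n$, in Proposition \ref{horse} are disjoint. By Lemma \ref{volume},
$$m\{z\colon\delta_z^n\in\mathcal U\}\ge C^{-1}e^{(A-d)n}.$$
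Let $A$ increase to $h^*(\nu)$, and pass to real times as in Proposition \ref{upper}. This proves \eqref{low}. It also shows that $h^*\le d$, that is, $\mathscr I\ge0$.

Proposition \ref{upper} and the compactness of $\mathcal M$ give \eqref{up}. Finally, if $A<\mathscr I(\nu)$ and $\mathcal U$ is an open neighborhood as in Proposition \ref{upper}, then \eqref{low} forces $\mathscr I\ge A$ on $\mathcal U$. Hence $\mathscr I$ is lower semi-continuous. \qed

\section{Structure of the rate function}

\subsection{Entropy and escape of mass}\label{escape}

\begin{proof}[Proof of Theorem B]
The inequality is the lower semi-continuity of $\mathscr I=d-h^*$.

For the second statement, let $\mathcal U$ be a closed convex neighborhood of $\nu$ and let $A<h^*(\nu)$. Take $K^*$, $\rho$ and $F_n$ from Proposition \ref{horse}. There is $\rho'>0$ such that points of $K^*$ with $\dist_0\le\rho'$ satisfy $\dist_1\le\rho$. By \eqref{concat}, any two points of $F_n$ are more than $\rho'$ apart at some integer time in $[0,n)$. So $F_n$ is separated for $f$ in the usual sense.

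Let $\mu$ be a limit point of $(\#F_n)^{-1}\sum_{w\in F_n}\bar\delta_w^n$. It is an $f$-invariant probability measure on $K^*$. Misiurewicz's argument for the variational principle \cite[proof of Theorem 8.6]{Wal} gives $h(\mu)\ge A$. Thus $\Psi(\mu)$ is a compactly supported flow-invariant probability measure in $\mathcal U$, of entropy at least $A$.

Let $\mathcal U$ shrink to $\nu$ and $A$ increase to $h^*(\nu)$. By the first statement, the entropies converge to $h^*(\nu)$.
\end{proof}

\subsection{Zeros of the rate function}
We return to the original submanifold $X$ of the stratum. The next lemma uses the near independence of horocycle averages at different scales, as in Chaika and Eskin \cite{CE}.

\begin{lemma}\label{horo}
Let $\phi$ be continuous with compact support, let $b\in\mathbb R$, and put $\psi=\phi\circ u_b-\phi$. For every $\varepsilon>0$, the measure $m\{z\colon|\int\psi\,d\delta_z^T|>3\varepsilon\}$ decays exponentially in $T$.
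\end{lemma}

\begin{proof}
Let $t$ be large with $e^{2t}$ an integer, and use the intervals of level $k$ from the proof of Lemma \ref{tail}. For fixed $z$, put $G_k(r)=\psi(g_{kt+t/2}u_rz)$.

An interval of level $k$ is mapped to a horocycle arc of length $e^t$. So the mean of $G_k$ over it is at most $2|b|\|\phi\|_\infty e^{-t}$ in absolute value. An interval of level $k+1$ is mapped to an arc of length $e^{-t}$, so $G_k$ is almost constant on it. For large $t$, it follows that $G_k$ is uniformly within $\varepsilon/2$ of the bounded martingale difference
$$\mathbb E(G_k\mid\text{level }k+1)-\mathbb E(G_k\mid\text{level }k).$$
Azuma's inequality and the invariance of $m$ give $c>0$ such that
$$m\bigg\{z\colon\bigg|\frac1n\sum_{k=0}^{n-1}\psi(g_{kt}z)\bigg|>\varepsilon\bigg\}\le2e^{-cn}.$$

If $|\int\psi\,d\delta_z^{nt}|>2\varepsilon$, then $g_sz$ belongs to this set for a proportion at least $\varepsilon/\|\psi\|_\infty$ of $s\in[0,t]$. Markov's inequality now gives exponential decay at the times $nt$, and the lemma follows.
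\end{proof}

\begin{proof}[Proof of Theorem C]
Let $\mathscr I(\nu)=0$. Since $\mathscr I\ge0$ on probability measures, we have $h(\nu)\le d|\nu|$. Hence $|\nu|=1$ and $h(\nu)=d$.

By \eqref{low}, no neighborhood of $\nu$ has exponentially small probability. So Lemma \ref{horo} shows that $\nu$ is invariant under every $u_b$. The measure $\delta_z^T$ is also the backward empirical mean of $g_Tz$. The same argument in backward time therefore gives invariance under the opposite horocycle flow. Thus $\nu$ is $\SL$-invariant.

By \cite{EM}, each $\SL$-ergodic component $m'$ of $\nu$ is affine, with support in $X$ of some dimension $d'\le d$. Theorem A applied to $m'$ gives $h(m')\le d'$. Since $h(\nu)=d$, almost every component has $d'=d$. Such a component is absolutely continuous with respect to $m$, and so equals $m$ by ergodicity. Hence $\nu=m$.

Conversely, \eqref{up} with $\mathcal K=\mathcal M$ and lower semi-continuity show that $\mathscr I$ has a zero. By the above, this zero is $m$.
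\end{proof}

\begin{proof}[Proof of the Corollary]
(i) By the Contraction Principle, the time averages of $\phi$ satisfy the LDP with rate function $q_\phi$, and the infimum defining $q_\phi$ is attained when finite. The function $q_\phi$ is convex because $\mathscr I$ is affine on $\mathcal M(g)$. Its only zero is $\int\phi\,dm$, by Theorem C. By convexity, its infima over the interior and the closure of $J$ agree.

(ii) Since $m(K)<1$, the open set $\{\nu\colon\nu(K)<1-\theta\}$ contains $(1-\theta)m$, where $\mathscr I=\theta$. This gives the lower estimate.

For the upper one, take compactly supported continuous functions $0\le\phi_k\le1$ increasing to $1$. The compact sets $\{\nu\colon\int\phi_k\,d\nu\le1-\theta\}$ decrease to $\{\nu\colon|\nu|\le1-\theta\}$, on which $\mathscr I\ge\theta$. By lower semi-continuity, $\mathscr I>\theta-\varepsilon/2$ on one of them. Take $K_0$ to be the support of the corresponding $\phi_k$, and apply \eqref{up}.
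\end{proof}

\end{document}
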